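\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\dd{{\rm d}}
\def\eps{\varepsilon}
\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\s{\mathfrak{s}}
\def\div{\operatorname{div}}
\def\Op{\operatorname{Op}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}
\title[Supercritical limit at positive temperature]{Supercritical mean--field limit at positive temperature for planar Coulomb dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the kinetic incompressible Euler equation from Newton's law for $N$ point charges on the two-dimensional torus, with permittivity $\eps$ as small as a negative power of $N$. The Coulomb force is not regularized, there is no noise, and a uniform time-dependent magnetic field is allowed. Earlier results in this scaling require monokinetic data; for distributed velocities, $\eps$ could vanish only logarithmically and the force was cut off. Our limit holds for well-prepared independent data, for as long as the limit solution is smooth and Penrose stable. For short times, this covers local Maxwellians of any fixed temperature with any analytic divergence-free mean velocity. The proof compares the particles with a Vlasov solution whose low frequencies are steered by the particles themselves. It uses a square-root multiplier for the linearized plasma and a Morawetz inequality for small clusters of charges.
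\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the combined mean-field and quasi-neutral limit of a Coulomb system whose temperature stays fixed in the limit.

\subsection{The particle system}
Let $V$ be the zero-mean solution of $\Delta V=1-\delta_0$ on $\T^2=\R^2/\mathbb Z^2$. Let $B\in C^\infty(\R)$ be given, possibly zero, and put $\xi^\perp=(-\xi_2,\xi_1)$. We study
\begin{equation}\tag{NB$\eps$}\label{NB}
\dot x_i=\xi_i,\qquad \dot\xi_i=-B(t)\xi_i^\perp+F_i,\qquad F_i=-\frac1{N\eps}\sum_{j\ne i}\nabla V(x_i-x_j).
\end{equation}
If the initial positions are distinct, the solution is global \cite[Section 6]{BCY}. The flow preserves Lebesgue measure. We write $y=(x,\xi)$, $Y=(y_1,\dots,y_N)$ and $\mu_N(t)=\frac1N\sum_i\delta_{y_i(t)}$. For fixed $\eps$, the mean-field equation is
\begin{equation}\tag{VPB$\eps$}\label{VP}
\partial_tf+\xi\cdot\nabla_xf-(\nabla\phi+B\xi^\perp)\cdot\nabla_\xi f=0,\qquad -\eps\Delta\phi=\int f\,\dd\xi-1 .
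\end{equation}

\subsection{The supercritical limit}
At temperatures of order one, $\sqrt\eps$ is both the Debye length and the plasma period, up to constants. In the supercritical scaling, $\eps$ is a negative power of $N$, so a unit of time contains polynomially many plasma periods. The formal limit is the kinetic incompressible Euler equation of Brenier \cite{Br89}, here with a Lorentz force:
\begin{equation}\tag{KEB}\label{KE}
\partial_tf+\xi\cdot\nabla_xf-(\nabla p+B\xi^\perp)\cdot\nabla_\xi f=0,\qquad \int f\,\dd\xi=1,\qquad\int_{\T^2}p\,\dd x=0 .
\end{equation}
The incompressible Euler equations are the special case $f=\delta(\xi-v(t,x))$ of zero temperature.

\subsection{Previous literature}
The supercritical limit was introduced by Han-Kwan--Iacobelli \cite{HKI}, who combined the modulated energies of Brenier \cite{Br00} and Duerinckx--Serfaty \cite{Ser}. Rosenzweig \cite{Ros} and Rosenzweig--Serfaty \cite{RS} found the optimal range of $\eps$ and treated confined systems. Ben-Porat--Chen--Yuan \cite{BCY} added an inhomogeneous magnetic field. All these theorems concern monokinetic data, since the modulated energy dominates the temperature. In \cite[Section 1.1]{RS}, the kinetic incompressible Euler equation is identified formally as the limit for general data.

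For distributed velocities, the closest result is due to Griffin-Pickering--Iacobelli \cite{GPI}. They treat extended charges, with $\eps$ vanishing no faster than a negative power of $\log N$. For point charges in the plane, even the limit with $\eps$ fixed is recent. It was proved by Duerinckx--Jabin \cite{DJ}, without a rate; see also Feistl-Held--Pickl \cite{FP} for a small cut-off and Nam--Nguyen \cite{NN} for vanishing noise. Mean-field limits on polynomially long times are known for smooth forces near stable homogeneous states \cite{CR}.

At the kinetic level, Grenier \cite{Gr} justified the quasi-neutral limit for analytic data. Near profiles that violate the condition of Penrose \cite{Pen}, the limit can fail \cite{HKH}, and the limit equations are ill-posed in Sobolev spaces \cite{HKN,Bar}. Han-Kwan--Rousset \cite{HKR} proved the limit for Penrose stable Sobolev data in the screened model for ions, which has no fast plasma oscillations.

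\subsection{New difficulties and strategy}
General stability estimates for \eqref{VP} lose at least a factor $e^{Ct/\sqrt\eps}$, while the discreteness of the particles is only polynomially small. This is the origin of the logarithmic restriction.

\smallskip
\noindent\textbf{Kinetic level:} We prove a linear estimate that is uniform in $\eps$. As in \cite{HKR}, the density response is treated as a pseudo-differential operator with a large parameter. Here its symbol $\eps+d$ is not elliptic, because it nearly vanishes at the plasma frequency. The Penrose condition says that $d$ avoids the negative axis. Hence both $\eps d^{-1/2}$ and $d^{1/2}$ have positive real part, and $d^{-1/2}$ is a multiplier for all $\eps$ at once.

\smallskip
\noindent\textbf{Particle level:} We use a pathwise form of the relative entropy method \cite{Yau,JW}. With a fixed reference state, the entropy inequality has the rate $\eps^{-1/2}$. We therefore add to \eqref{VP} a small external potential that records the low Fourier modes of the particle field. Only few such potentials are needed, so they can be selected after the trajectory is known. Landau damping is then used only in a deterministic problem, and the remaining entropy production comes from short distances. Close encounters are controlled by an interaction Morawetz inequality in the spirit of \cite{CKSTT}, applied to groups of particles with nearly equal velocities. Morawetz weights were used differently, on cumulants, in \cite{NN}.

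\subsection{Main results}
For $\Re z>0$ and $k\in\R^2$, define
\begin{equation}\label{d}
d(t,x,z,k)=\int\frac{f(t,x,\xi)}{(z+ik\cdot\xi)^2}\,\dd\xi=\int_0^\infty e^{-z\sigma}\sigma\hat f(t,x,\sigma k)\,\dd\sigma ,
\end{equation}
where $\hat f$ is the Fourier transform in $\xi$.

\begin{defn}
A smooth solution $(f,p)$ of \eqref{KE} on an open interval $J$, with $f>0$, is \emph{stable} if the following hold uniformly on compact subintervals:
\begin{itemize}
\item[(S1)] $f\le Ce^{-c|\xi|^2}$, and $|\partial_{x,\xi}^\alpha\log f|\le C_\alpha\langle\xi\rangle^2$ for all $\alpha$;
\item[(S2)] $d\notin(-\infty,0]$ and $|d|\ge c\,(|z|+|k|)^{-2}$, for all $\Re z>0$ and $k\in\R^2$.
\end{itemize}
\end{defn}

Condition (S2) is the Penrose condition for each profile $f(t,x,\cdot)$ and every Debye length. It holds for single-humped profiles (Lemma \ref{hump}), and it involves no smallness.

\begin{thm}\label{main}
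Let $(f,p)$ be a stable solution of \eqref{KE} on an open interval $J\supset[0,T]$. There are $\kappa,\eps_0,c,C>0$ and smooth probability densities $f^{\rm in}_\eps$, with
\begin{equation}\label{prep}
|\partial^\alpha_{x,\xi}(f_\eps^{\rm in}-f(0))|\le C_\alpha\,\eps\, e^{-c|\xi|^2}\qquad\text{for all }\alpha,
\end{equation}
such that the following holds. Suppose that
\begin{itemize}
\item[(i)] $N^{-\kappa}\le\eps\le\eps_0$;
\item[(ii)] the initial data of \eqref{NB} are independent with law $f^{\rm in}_\eps$, or more generally have a joint density bounded by $e^{N^\kappa}(f_\eps^{\rm in})^{\otimes N}$.
\end{itemize}
Then
\[
\mathbb P\Big(\sup_{t\in[0,T]}W_1\big(\mu_N(t),f(t)\big)>C\eps\Big)\le e^{-N^\kappa}.
\]
If $p\equiv0$, then $f_\eps^{\rm in}=f(0)$.
\end{thm}

The next result supplies stable solutions. They are the warm counterparts of the data in \cite{HKI,BCY}. Let $M_\theta(\xi)=(2\pi\theta)^{-1}e^{-|\xi|^2/2\theta}$.

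\begin{thm}\label{exist}
Let $\theta>0$, and let $v$ be a real-analytic divergence-free vector field on $\T^2$. Then \eqref{KE} has a stable solution on a neighborhood of $t=0$ with $f(0)=M_\theta(\xi-v(x))$.
\end{thm}

Some comments on these statements follow.
\begin{itemize}
\item[(a)] At positive temperature the limit is not the Euler system. For $B=0$ and $v=(0,\sin2\pi x_1)$, the solution is $f=M_\theta(\xi_1,\xi_2-\sin2\pi(x_1-t\xi_1))$, $p=0$. Its current is $e^{-2\pi^2\theta t^2}v$, whereas $v$ is a steady Euler flow.
\item[(b)] The correction \eqref{prep} prepares the data so that plasma oscillations are not excited. We do not treat ill-prepared data.
\item[(c)] The exponent $\kappa$ depends on $f$, $B$ and $T$. It is small, and we do not reach the monokinetic range $N\eps\to\infty$. Heuristically, the collision frequency is $(N\eps^{3/2})^{-1}$, so \eqref{KE} is not expected below $\eps=N^{-2/3}$.
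\item[(d)] Unlike \cite{BCY}, we need $B$ to be independent of $x$. This makes the bounds on the characteristics uniform in $\xi$.
\end{itemize}

Section \ref{sec2} contains the formal derivation and the linear response formula. Theorem \ref{exist} is proved in Section \ref{sec3}. Section \ref{sec4} treats the quasi-neutral limit with an external potential, and Section \ref{sec5} proves Theorem \ref{main}. The estimate on close encounters is in Section \ref{sec6}, and a symbol estimate is in the appendix.

\section{Formal Derivation and Linear Response}\label{sec2}

Let $\rho,j,\Pi$ be the integrals of $f$ against $1,\xi,\xi\otimes\xi$. The Vlasov equation with potential $\phi$ gives
\begin{equation}\label{mom}
\partial_t\rho+\div j=0,\qquad\partial_t^2\rho=\div\div\Pi+B\div j^\perp+\div(\rho\nabla\phi).
\end{equation}
As $\eps\to0$, the Poisson equation forces $\rho=1$. The limit $p$ of $\phi$ then solves
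\begin{equation}\label{press}
-\Delta p=\div\div\Pi+B\div j^\perp .
\end{equation}

We now set up the perturbation theory around a stable solution. Fix $I=[t_-,t_+]\subset J$ with $t_-<0<T<t_+$. For a potential $\phi$, let $(X,\Xi)(s;t,y)$ be the characteristic that passes through $y$ at time $t$. Set
\[
f[\phi](t,y)=f\big(t_-,(X,\Xi)(t_-;t,y)\big),\qquad\rho[\phi]=\int f[\phi]\,\dd\xi,
\]
so that $f[p]=f$. The Lorentz force is linear in $\xi$ and independent of $x$. Hence, if $\phi\in L^\infty_tC^{n+1}_x$, then $|\Xi|-|\xi|$ is bounded, and so are the $y$-derivatives of the flow of orders $1,\dots,n$. Thus $f[\phi]$ satisfies (S1) for $|\alpha|\le n$. If $\phi$ is smooth, the derivatives of the flow in $s$ and $t$ grow polynomially in $\xi$.

We write $|\psi|_n=\sup_{t\le t_1}\|\psi(t)\|_{C^n(\T^2)}$, where the final time $t_1$ will be clear from the context.

\begin{lem}\label{resp}
Let $\bar\phi$ be smooth, $\bar f=f[\bar\phi]$, and let $(X,\Xi)$ be the flow of $\bar\phi$. For $\psi$ vanishing when $t<t_-$, put
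\begin{equation}\label{Leul}
\mathcal L\psi(t,x)=\int_{t_-}^t\!\int(\nabla\psi\cdot\nabla_\xi\bar f)\big(s,(X,\Xi)(s;t,y)\big)\,\dd\xi\,\dd s .
\end{equation}
\begin{itemize}
\item[(i)] If $n\ge2$ and $|\psi|_n\le1$, then
\[
|\rho[\bar\phi+\psi]-\rho[\bar\phi]|_{n-1}\le C|\psi|_n,\qquad|\rho[\bar\phi+\psi]-\rho[\bar\phi]-\mathcal L\psi|_{n-2}\le C|\psi|_n^2 .
\]
\item[(ii)] We have $\mathcal L=\div\mathcal A\nabla$, where
\begin{equation}\label{A}
\mathcal AW(t,x)=\int_0^\infty\!\!\int\mathsf J(t,\sigma,y)\,W\big(t-\sigma,X(t-\sigma;t,y)\big)\bar f(t,y)\,\dd\xi\,\dd\sigma .
\end{equation}
Here $\mathsf J$ is the derivative of the position at time $t$ with respect to the velocity at time $t-\sigma$, along the characteristic through $(t,y)$. The matrix $\sigma^{-1}\mathsf J$ is smooth and equals the identity at $\sigma=0$.
\end{itemize}
\end{lem}

\begin{proof}
The difference $g=f[\bar\phi+\psi]-\bar f$ is transported by the perturbed flow, with source $\nabla\psi\cdot\nabla_\xi\bar f$. The difference between $g$ and its linearization is transported by the unperturbed flow, with source $\nabla\psi\cdot\nabla_\xi g$. Duhamel's formula gives (i). For (ii), test \eqref{Leul} with a function $a(x)$ and change variables by the flow. An integration by parts in the velocity at time $s$ gives $\int a\,\mathcal L\psi=-\int\nabla a\cdot\mathcal A\nabla\psi$.
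\end{proof}

The linearized Poisson equation is therefore governed by
\[
\mathcal P=-\eps\Delta-\mathcal L=-\div(\eps+\mathcal A)\nabla .
\]
If the coefficients are frozen and the characteristics are replaced by straight lines, $\mathcal A$ has the scalar symbol $d$.

\section{Stable Solutions of \eqref{KE}}\label{sec3}

For a unit vector $e$, let $F_e$ be the density of $\xi\cdot e$ under $f(t,x,\cdot)$.

\begin{lem}\label{hump}
Assume {\rm(S1)}. Suppose that for all $t,x,e$ there is $u_0$ such that $(u-u_0)F_e'(u)<0$ for $u\ne u_0$. Then {\rm(S2)} holds.
\end{lem}

\begin{proof}
For $k=0$ we have $d=z^{-2}$. For $k=|k|e\ne0$ and $\omega=iz/|k|$, we have $|k|^2d=-\int F_e'(u)(u-\omega)^{-1}\dd u$. Since $\int F_e'=0$,
\[
\Im\big[(\omega-u_0)|k|^2d\big]=-\Im\omega\int\frac{(u-u_0)F_e'(u)}{|u-\omega|^2}\,\dd u>0 .
\]
This excludes $d\le0$. By Lemma \ref{symb}, $d$ extends continuously to $\Re z=0$, $(z,k)\neq0$. There $|k|^2\Im d=-\pi F_e'(\omega)$, which vanishes only at $\omega=u_0$, and at that point $d>0$. The lower bound follows from homogeneity and compactness.
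\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}] There are two steps.

\smallskip
\textbf{1. Existence.} Let $(x+S_t\xi,O_t\xi)$ be the flow of the potential $0$, and let $g(t,x,\xi)=f(t,x+S_t\xi,O_t\xi)$. The Vlasov equation becomes
\[
\partial_tg=\nabla p(t,x+S_t\xi)\cdot O_t(\nabla_\xi-S_t^\top\nabla_x)g=:Q_t(g,g),
\]
where we define $p$ by \eqref{press}. Let $\hat g(k,\eta)$ be the Fourier transform in both variables. Then $|\hat p(k)|\lesssim\sum_{|\beta|\le2}|\partial_\eta^\beta\hat g(k,S_t^\top k)|$. For $\hat g$ of class $C^2$ in $\eta$, set
\[
\|g\|_{\lambda,l}=\sum_k\sum_{|\beta|\le2}\sup_\eta\,e^{\lambda(|k|+|\eta|)}(1+|k|+|\eta|)^l|\partial_\eta^\beta\hat g(k,\eta)| .
\]
The transform of $Q_t$ at $(k,\eta)$ couples the frequencies $(k',S_t^\top k')$ and $(k-k',\eta-S_t^\top k')$. The triangle inequality gives
\[
\|Q_t(g_1,g_2)\|_{\lambda,1}\lesssim\|g_1\|_{\lambda,2}\|g_2\|_{\lambda,1}+\|g_1\|_{\lambda,1}\|g_2\|_{\lambda,2}.
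\]
Hence $g\mapsto Q_t(g,g)$ is Lipschitz on bounded sets from $\|\cdot\|_{\lambda,1}$ to $\|\cdot\|_{\lambda',1}$, with constant $C/(\lambda-\lambda')$. The datum has finite norm for small $\lambda$. Nishida's abstract Cauchy--Kovalevskaya theorem \cite{Ni} gives a solution near $t=0$.

The pressure is analytic in $x$. So $f$ is given by the characteristics and satisfies (S1), and differentiating \eqref{press} shows that $p$ is smooth in $t$. By \eqref{mom}, $r=\rho-1$ solves $\partial_t^2r=\div(r\nabla p)$ with zero Cauchy data. It is analytic in $x$, so it vanishes.

\smallskip
\textbf{2. Stability.} Put $h=-\log f$ and $\xi'=\xi-v(x)$. The characteristics give
\[
h=\frac{|\xi'|^2}{2\theta}+\log(2\pi\theta)+O(|t|\langle\xi'\rangle^2),\qquad\nabla_\xi h=\frac{\xi'}\theta+O(|t|\langle\xi'\rangle).
\]
Let $u'=u-e\cdot v(x)$. For small $t$, the first relation implies $\int_{\xi\cdot e=u}\langle\xi'\rangle f\lesssim\langle u'\rangle F_e(u)$. The second then yields
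\[
F_e'(u)=-F_e(u)\big(u'/\theta+O(|t|\langle u'\rangle)\big).
\]
Thus $u'F_e'<0$ for $|u'|\ge1$. On $|u'|\le1$ we have $(\log F_e)''<0$ for small $t$, by continuity. Both statements are uniform in $x$ and $e$, and Lemma \ref{hump} applies.
\end{proof}

\section{The Quasi-Neutral Limit}\label{sec4}

Call a smooth potential $\bar\phi$, depending on $\eps$, \emph{admissible} if $\bar\phi-p$ is supported in $I\times\T^2$ and $\|\bar\phi-p\|_{C^n}\le C_n\eps$ for all $n$. Throughout this section $\eps$ is small, and constants do not depend on it. They may depend on the $C_n$. Numbers of lost derivatives and powers of $\eps^{-1}$ do not.

By \eqref{Leul}, $(-\eps\Delta)^{-1}\mathcal L$ is a Volterra operator on $L^\infty(I;C^1)$. So for each bounded $S$ of zero spatial mean, $\mathcal P\psi=S$ has a unique solution of zero mean. Its values up to time $t$ depend only on those of $S$ up to time $t$.

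\begin{thm}\label{linear}
Let $\bar\phi$ be admissible. For each $n$ there is $n'$ such that, if $S\in C^{n'}(I\times\T^2)$ has zero spatial mean and vanishes near $t_-$, then the solution of $\mathcal P\psi=S$ satisfies
\[
\|\psi\|_{C^n(I\times\T^2)}\le C\|S\|_{C^{n'}(I\times\T^2)} .
\]
\end{thm}

\begin{proof} The proof has five steps. By density, we may take $S$ smooth.

\smallskip
\textbf{1. Short memory.} Write $X(t-\sigma;t,y)=x-\sigma\eta$. Then $D_\xi\eta=\mathrm{Id}+O(\sigma)$ uniformly. Fix $\sigma_0>0$ such that $[t_--3\sigma_0,t_++\sigma_0]\subset J$ and $|D_\xi\eta-\mathrm{Id}|\le\frac12$ for $\sigma\le2\sigma_0$. For such $\sigma$, the map $\xi\mapsto\eta$ is a diffeomorphism and $\langle\eta\rangle\simeq\langle\xi\rangle$.

Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Insert $\chi(\sigma/\sigma_0)$ and $1-\chi(\sigma/\sigma_0)$ in \eqref{A} to write $\mathcal A=\mathcal A^\flat+\mathcal A^\sharp$. Then
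\[
\mathcal A^\flat W(t,x)=\int_0^\infty\!\!\int\sigma G(t,x,\sigma,\eta)W(t-\sigma,x-\sigma\eta)\,\dd\eta\,\dd\sigma .
\]
The matrix $G$ and all its derivatives are uniformly Schwartz in $\eta$, and $G|_{\sigma=0}=\bar f\,\mathrm{Id}$. We extend $G$ and $d$ to $t\in\R$ by composing with a smooth map $\R\to[t_--\sigma_0,t_++\sigma_0]$ that has bounded derivatives and is the identity on $I$.

\smallskip
\textbf{2. Symbols.} Let $z=\gamma+i\tau$ with $\gamma\ge1$, and let $\Lambda=(|z|^2+|k|^2)^{1/2}$. Write $a\in S^l$ if $|\partial_{t,x}^\alpha\partial_{\tau,k}^\beta a|\le C_{\alpha\beta}\Lambda^{l-|\beta|}$ uniformly in $\gamma$. We use the usual rules for products, adjoints and boundedness. We also use the sharp G\aa rding inequality \cite[Theorem 18.6.7]{Ho}: if $a\in S^l$ and $\Re a\ge0$, then
\[
\Re\langle\Op(a)u,u\rangle\ge-C\|\Lambda^{(l-1)/2}u\|^2 .
\]
All constants are uniform in $\gamma$. Norms are those of $L^2(\R\times\T^2)$; the statements pass from $\R^3$ to periodic functions by means of slowly varying cut-offs.

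The operator $e^{-\gamma t}\mathcal A^\flat e^{\gamma t}$ has symbol $\int_0^\infty e^{-z\sigma}\sigma\hat G(t,x,\sigma,\sigma k)\,\dd\sigma$. We have $G=f\,\mathrm{Id}+\eps G_0+\sigma G_1$, with $G_0,G_1$ uniformly Schwartz. Lemma \ref{symb} gives $d\in S^{-2}$ and, for any fixed $l$,
\begin{equation}\label{Asym}
A:=\Lambda^le^{-\gamma t}\mathcal A^\flat e^{\gamma t}\Lambda^{-l}\in\Op(d)+\eps\Op S^{-2}+\Op S^{-3}.
\end{equation}

By (S2), the principal branch $m=d^{-1/2}$ is defined, $m\in S^1$ and $|m|\simeq\Lambda$. As a function of $z$, it maps the right half-plane holomorphically into itself. Since $\int f\,\dd\xi=1$, we have $m/z\to1$ as $z\to+\infty$. The Herglotz representation therefore gives $\Re m\ge\Re z$. Hence
\begin{equation}\label{pos}
\Re m\ge\gamma,\qquad\Re(md)=\frac{\Re m}{|m|^2}\ge c\gamma\Lambda^{-2}.
\end{equation}
Moreover $m=z$ at $k=0$, so $\nabla_xm$ vanishes there. Using Taylor's formula where $|k|\le|z|$, and division where $|k|\ge|z|/2$, we obtain
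\begin{equation}\label{comm}
\nabla_xm=b\,k\qquad\text{for some matrix }b\in S^0 .
\end{equation}

\smallskip
\textbf{3. The energy estimate.} Let $\lambda\ge\eps$ and $\mathcal P_\lambda^\flat=-\div(\lambda+\mathcal A^\flat)\nabla$. Suppose $\mathcal P_\lambda^\flat\psi=S$ on $\R\times\T^2$, with $\psi$ of zero spatial mean. Put $u=\Lambda^le^{-\gamma t}\psi$ and $W=\nabla u$, and test the equation with $\Op(\bar m)u$. By \eqref{comm},
\[
\langle\Lambda^le^{-\gamma t}S,\Op(\bar m)u\rangle=\big\langle(\lambda+A)W,\ \Op(\bar m)W+\Op(b')W\big\rangle,\qquad b'\in S^0 .
\]
By \eqref{Asym}, the right side equals $\langle\Op(\lambda m+md)W,W\rangle$ up to an error $O(\lambda\|W\|^2+\|\Lambda^{-1}W\|^2)$. Apply the G\aa rding inequality to $m-\gamma\in S^1$ and to $md-c\gamma\Lambda^{-2}\in S^{-1}$. By \eqref{pos},
\[
(c\gamma-C)\big(\lambda\|W\|^2+\|\Lambda^{-1}W\|^2\big)\le C\|\Lambda^{l+2}e^{-\gamma t}S\|\,\|\Lambda^{-1}u\| .
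\]
Since $u$ has zero mean, $\|\Lambda^{-1}u\|\le\|\Lambda^{-1}W\|$. Write $\|\psi\|_{l,\gamma}=\|\Lambda^le^{-\gamma t}\psi\|$. For $\gamma$ large, depending on $l$ but not on $\lambda$ or $\eps$, we conclude that
\begin{equation}\label{apriori}
\|\psi\|_{l-1,\gamma}\le C\|\mathcal P^\flat_\lambda\psi\|_{l+2,\gamma}.
\end{equation}

\smallskip
\textbf{4. Solvability.} We must check that \eqref{apriori} applies to the Volterra solution. Let $H^l_+$ be the space of functions with zero mean and finite norm $\|\cdot\|_{l,\gamma}$ that are supported in $t\ge t_-$. We have $\mathcal P_\lambda^\flat=-\lambda\Delta(1+\mathcal K/\lambda)$, where $\mathcal K=\Delta^{-1}\div\mathcal A^\flat\nabla$ maps $H^l_+$ to $H^{l+1}_+$.

For $\psi\in H^l_+$, the difference $\psi-(-\mathcal K/\lambda)^5\psi$ is controlled by $(1+\mathcal K/\lambda)\psi$. So is $(-\mathcal K/\lambda)^5\psi$, by \eqref{apriori}. Hence $1+\mathcal K/\lambda$ is bounded below on $H^l_+$, locally uniformly in $\lambda\ge\eps$. It is invertible for large $\lambda$, and so for $\lambda=\eps$ by the method of continuity. For smooth sources of compact support, the solution lies in every $H^l_+$, and on $I$ it is the Volterra solution.

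We extend the source past any $t_1\in I$ and use the Sobolev embedding. This gives
\begin{equation}\label{short}
\|\psi\|_{C^n(\{t\le t_1\})}\le C\|\mathcal P_\eps^\flat\psi\|_{C^{n+5}(\{t\le t_1\})}.
\end{equation}

\smallskip
\textbf{5. Long memory.} The equation reads $\mathcal P^\flat_\eps\psi=S+\div\mathcal A^\sharp\nabla\psi$. By \eqref{A},
\[
\|\div\mathcal A^\sharp\nabla\psi\|_{C^n(\{t\le t_1\})}\le C\|\psi\|_{C^{n+2}(\{t\le t_1-\sigma_0\})}.
\]
Finitely many applications of \eqref{short} cover $I$.
\end{proof}

The sources in the application are not smooth in time. This costs a power of $\eps^{-1}$.

\begin{cor}\label{rough}
There are $n_0$ and $a_0$ with the following property. If $S$ has zero spatial mean and vanishes for $t<0$, the solution of $\mathcal P\psi=S$ satisfies $|\psi|_0\le C\eps^{-a_0}|S|_{n_0}$, for every final time $t_1\le T$.
\end{cor}

\begin{proof}
Set $S=0$ for $t>t_1$ and let $U=(-\eps\Delta)^{-1}$. Then
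\[
\psi=\sum_{i<l}U(\mathcal LU)^iS+\psi',\qquad\mathcal P\psi'=(\mathcal LU)^lS .
\]
In \eqref{Leul}, a time derivative falls on the upper limit or on the flow. So $\mathcal L$ gains one time derivative at the price of finitely many space derivatives. For $l$ and $n_0$ large, $(\mathcal LU)^lS$ is therefore $O(\eps^{-l}|S|_{n_0})$ in $C^{n'}(I\times\T^2)$. Apply Theorem \ref{linear} with $n=0$.
\end{proof}

Given an external potential $\zeta$ of zero mean, consider on $[0,T]$ the Vlasov equation in \eqref{VP} coupled to
\begin{equation}\label{forced}
\phi=\eps^{-1}V*\rho+\zeta .
\end{equation}

\begin{thm}\label{stab}
There are integers $n_1,M$ and probability densities $f_\eps^{\rm in}$ satisfying \eqref{prep} with the following property. Let $\zeta$ be piecewise constant in time, with $|\zeta|_{n_1+1}\le\eps^M$. Then the problem \eqref{forced} with datum $f^{\rm in}_\eps$ has a unique solution $f^\zeta$ on $[0,T]$. Uniformly in $\eps$ and $\zeta$, it satisfies $|\phi-p|_3\le C\eps$, the bounds {\rm(S1)} for $|\alpha|\le2$, and
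\begin{equation}\label{Wf}
\sup_{t\le T}W_1(f^\zeta(t),f(t))\le C\eps .
\end{equation}
\end{thm}

\begin{proof} We first prepare the data and then run a bootstrap. Take $n_0\ge1$, and put $n_1=n_0+2$, $a=a_0+2n_1$ and $M=2a+2$.

\smallskip
\textbf{1. An approximate solution.} Let $\vartheta(t)$ be smooth, equal to $0$ near $t_-$ and to $1$ for $t\ge0$. Define the residual
\[
r(\phi)=-\eps\Delta\phi-\rho[\phi]+1+(1-\vartheta)\eps\Delta p .
\]
Start from $\phi_0=p$, so that $r(\phi_0)=-\vartheta\eps\Delta p$. Let $\mathcal L_p,\mathcal P_p$ be the operators associated with the background $p$. Set $\phi_{i+1}=\phi_i+\psi_i$, where $\mathcal P_p\psi_i=-r(\phi_i)$. Then
\[
r(\phi_{i+1})=-\big(\rho[\phi_i+\psi_i]-\rho[\phi_i]-\mathcal L_p\psi_i\big).
\]
By the Duhamel formulas in the proof of Lemma \ref{resp}, each $C^n(I\times\T^2)$ norm of this is bounded by $\|\psi_i\|(\|\psi_i\|+\|\phi_i-p\|)$, in some higher norm. By induction and Theorem \ref{linear}, $r(\phi_i)$ and $\psi_i$ are $O(\eps^{i+1})$ in every $C^n(I\times\T^2)$, and they vanish near $t_-$.

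Multiply $\phi_{M-1}-p$ by a cut-off that equals $1$ for $t\le T$ and vanishes near $t_+$. This gives an admissible $\bar\phi$ whose residual $\bar r$ is $O(\eps^M)$ on $[0,T]$. We define $f_\eps^{\rm in}=f[\bar\phi](0)$, and \eqref{prep} follows from Duhamel's formula. If $p\equiv0$, then $\bar\phi=0$.

\smallskip
\textbf{2. The bootstrap.} For fixed $\eps$, Picard iteration gives a unique local solution, which continues while $|\phi|_{n_1}$ stays bounded. Let $\psi=\phi-\bar\phi$, extended by zero to $t<0$. On $[0,T]$,
\[
-\eps\Delta(\psi-\zeta)=\rho[\bar\phi+\psi]-\rho[\bar\phi]-\bar r .
\]
Suppose $|\psi|_{n_1}\le1$. Corollary \ref{rough} and Lemma \ref{resp}(i) give
\[
|\psi|_0\le C\eps^{-a_0}(|\psi|_{n_1}^2+\eps^M).
\]
The same lemma and elliptic regularity give
\[
\sup_t\|\psi(t)\|_{C^{n_1,1/2}}\le C\eps^{-1}(|\psi|_{n_1}+\eps^M).
\]
We use the interpolation inequality $\|\psi\|_{C^{n_1}}\le\beta\|\psi\|_{C^{n_1,1/2}}+C\beta^{-2n_1}\|\psi\|_{C^0}$ with $\beta=c\eps$. It yields
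\[
|\psi|_{n_1}\le C\eps^{-a}\big(|\psi|_{n_1}^2+\eps^M\big).
\]
Since $\psi-\zeta$ is continuous in time with values in $C^{n_1}$, a continuity argument gives $|\psi|_{n_1}\le C\eps^{a+2}$ on $[0,T]$. The remaining claims follow by comparing the characteristics of $\phi$ and $p$.
\end{proof}

\section{The Supercritical Mean Field Limit}\label{sec5}

We fix the parameters
\begin{gather*}
q=N^\kappa,\qquad K=q^2,\qquad\delta_0=q^{-6},\qquad R=q^{12},\\
\delta=T/\lceil TN^{3/4}\rceil,\qquad r_1=N^{-15/16},\qquad r_2=N^{-9/8}.
\end{gather*}
Thus $\eps^{-1}\le q$, and $N$ is large if $\eps_0$ is small. We write $a\preccurlyeq b$ if $a\le CR^{C_*}b$ with a \emph{numerical} exponent $C_*$. We take $\kappa$ so small that each of the finitely many factors $R^{C_*}$ below is less than $N^{1/100}$, and that $\kappa(2n_1+6+M)<1/3$.

Split $V=V_L+V_S$, where $\hat V_L(k)=\chi(|k|/K)\hat V(k)$ for $k\in2\pi\mathbb Z^2$. A dyadic decomposition in frequency gives
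\begin{equation}\label{VS}
|\nabla V_S(x)|\lesssim|x|^{-1}(1+K|x|)^{-2},\qquad|\nabla^2V_S(x)|\lesssim|x|^{-2}.
\end{equation}
We split further into odd kernels, $\nabla V_S=\Gamma_1+\Gamma_2+\Gamma_3$, where
\[
\Gamma_1=(1-\chi(|x|/r_1))\nabla V_S,\qquad\Gamma_3=\chi(|x|/r_2)\nabla V_S .
\]

Let $\mathcal Z$ be the set of real potentials $\zeta$ that are constant in time on each interval $[n\delta_0,(n+1)\delta_0)$, are supported on the frequencies $0<|k|\le2K$, and have Fourier coefficients in $N^{-2}(\mathbb Z+i\mathbb Z)$ of modulus at most $N^{-1/3}$. Then
\[
\log|\mathcal Z|\lesssim K^2\delta_0^{-1}\log N,\qquad\text{so that}\qquad|\mathcal Z|\le e^R .
\]
Each $\zeta\in\mathcal Z$ satisfies the hypothesis of Theorem \ref{stab}. Let $\rho^\zeta$ be the density of $f^\zeta$, and let $\s=-\nabla_\xi\log f^\zeta$. Then
\begin{equation}\label{score}
|\s|+|D_y\s|\lesssim\langle\xi\rangle^2,\qquad\int\s f^\zeta\,\dd\xi=0 .
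\end{equation}
Along a solution of \eqref{NB}, with $\rho_N=\frac1N\sum_i\delta_{x_i}$, define
\[
\mathcal H_\zeta(t)=\sum_i\log\frac{f^{\rm in}_\eps(y_i(0))}{f^\zeta(t,y_i(t))},\qquad\zeta_N(t)=\eps^{-1}V_L*(\rho_N-\rho^\zeta)(t).
\]
For an odd kernel $\Gamma$, put $h_\Gamma(y,y')=\Gamma(x-x')\cdot(\s(y)-\s(y'))$ and
\begin{equation}\label{D}
\mathcal D[\Gamma](t,Y)=\frac1{2N\eps}\sum_{i\ne j}h_\Gamma(y_i,y_j)-\frac1\eps\sum_i\s(y_i)\cdot(\Gamma*\rho^\zeta)(x_i).
\end{equation}

\begin{lem}\label{entropy}
For each $\zeta\in\mathcal Z$, each $t$ and each measurable set $E$,
\begin{equation}\label{liou}
\mathbb P\big(\mathcal H_\zeta(t)\le R,\ Y(t)\in E\big)\le e^{2R}f^\zeta(t)^{\otimes N}(E).
\end{equation}
Moreover,
\begin{equation}\label{dH}
\frac{\dd}{\dd t}\mathcal H_\zeta=\sum_i\s(y_i)\cdot\nabla(\zeta-\zeta_N)(x_i)-\sum_{l=1}^3\mathcal D[\Gamma_l](t,Y(t)).
\end{equation}
\end{lem}

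\begin{proof}
The initial density at $Y(0)$ is at most $e^{R+\mathcal H_\zeta(t)}f^\zeta(t)^{\otimes N}(Y(t))$, and the flow preserves Lebesgue measure. This proves \eqref{liou}. Since $\log f^\zeta$ solves the Vlasov equation, $\frac{\dd}{\dd t}\mathcal H_\zeta=\sum_i\s(y_i)\cdot(F_i+\nabla\phi(x_i))$. Insert \eqref{forced}, use $\nabla V_L(0)=0$, and symmetrize the sum containing $V_S$.
\end{proof}

We recall an inequality of Gin\'e--Lata\l a--Zinn \cite{GLZ}; see also \cite[Theorem 3.4]{HR}.

\begin{prop}\label{GLZ}
Let $y_1,\dots,y_N$ be independent with law $\nu$. Let $H$ be bounded and symmetric, with $\int H(y,\cdot)\,\dd\nu=0$ for all $y$. For $u\ge1$, with probability at least $1-Ce^{-u}$,
\[
\Big|\sum_{i\ne j}H(y_i,y_j)\Big|\lesssim N\|H\|_{L^2}\sqrt u+N\|H\|_{\rm op}\,u+\sqrt N\sup_y\|H(y,\cdot)\|_{L^2}\,u^{3/2}+\|H\|_\infty u^2,
\]
where $\|H\|_{\rm op}$ is the norm of the integral operator on $L^2(\nu)$.
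\end{prop}

Given a configuration $Y$ at time $t$, let $\bar y_i(t')$ be the characteristic of $f^\zeta$ with $\bar y_i(t)=y_i$. Bars also mark the relative position $x_{ij}=x_i-x_j$ and the relative velocity $w_{ij}=\xi_i-\xi_j$ along these curves. Call a pair \emph{$r$-close} if $|\bar x_{ij}|\le3r$ at some time in $[t,t+\delta]$. If $|\xi_i|,|\xi_j|\le R$, then
\begin{equation}\label{pass}
\int_t^{t+\delta}\frac{|\bar w_{ij}|+|\bar x_{ij}|}{\max(|\bar x_{ij}|,r_2)}\,\dd t'\lesssim\log N .
\end{equation}
Indeed, $\bar w_{ij}$ changes by $O(\delta(1+|w_{ij}|))$. If $|w_{ij}|\ge C\delta$ with $C$ large, the component of $\bar x_{ij}$ along $w_{ij}$ increases at a speed comparable to $|w_{ij}|$, and \eqref{pass} follows. Otherwise the integral is $O(\delta+\delta^2/r_2)$.

\begin{lem}\label{typical}
Let $\zeta\in\mathcal Z$ and $t\le T$. There is a set $\mathcal G(\zeta,t)$, whose complement has $f^\zeta(t)^{\otimes N}$-measure at most $e^{-6R}$, on which the following hold.
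\begin{itemize}
\item[(G1)] We have $\max|\xi_i|\le R$, $\sum\langle\xi_i\rangle^2\lesssim N$ and $W_1(\frac1N\sum\delta_{y_i},f^\zeta(t))\le N^{-1/5}$. Every disc of radius $r$ contains $O(Nr^2+R)$ positions.
\item[(G2)] For $|k|\le2K$ and $b\in\{1,\xi,\s\}$,
\[
\Big|\sum_ie^{ik\cdot x_i}b(y_i)-N\int e^{ik\cdot x}bf^\zeta\,\dd y\Big|\lesssim\sqrt{NR}.
\]
\item[(G3)] $|\mathcal D[\Gamma_1](t,Y)|\lesssim R/q$.
\end{itemize}
If $t\le T-\delta$, the following also hold.
\begin{itemize}
\item[(G4)] $\big|\int_t^{t+\delta}\mathcal D[\Gamma_2](t',\bar Y(t'))\,\dd t'\big|\lesssim\delta R/q$.
\item[(G5)] The number of $r_1$-close pairs is $\preccurlyeq N^{5/16}$, and that of $r_2$-close pairs is $\preccurlyeq N^{1/8}$.
\end{itemize}
\end{lem}

\begin{proof} We proceed in three steps.

\smallskip
\textbf{1. One-particle statistics.} The speed bound fails with probability $O(Ne^{-cR^2})$. From now on we condition each $y_i$ on $|\xi_i|\le R$. This keeps the particles independent and changes all means below by $O(e^{-R})$, which is harmless. The bound on $W_1$ fails with probability $O(e^{-cN^{1/5}})$, by \cite[Theorem 2]{FG} in dimension four. The rest of (G1), and (G2), follow from Bernstein's inequality and a union bound over polynomially many dyadic squares and frequencies.

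\smallskip
\textbf{2. Pair statistics.} By \eqref{score},
\[
h^1_\Gamma(y):=\int h_\Gamma(y,y')f^\zeta\,\dd y'=\s(y)\cdot(\Gamma*\rho^\zeta)(x),
\]
and $h^1_\Gamma$ has mean zero. So $H_\Gamma=(N\eps)^{-1}(h_\Gamma(y,y')-h^1_\Gamma(y)-h^1_\Gamma(y'))$ is centered in each variable, and
\[
\mathcal D[\Gamma]=\frac12\sum_{i\ne j}H_\Gamma(y_i,y_j)-\frac1{N\eps}\sum_ih^1_\Gamma(y_i).
\]
For $\Gamma=\Gamma_1$ or $\Gamma_2$, \eqref{VS} gives $\|\Gamma\|_{L^1}\lesssim1/K$ and $\|\Gamma\|_{L^2}^2\lesssim\log N$. Also $\int(1+|\s|^2)f^\zeta\dd\xi\lesssim1$. Young's inequality then gives, for speeds up to $2R$,
\begin{equation}\label{norms}
N\|H_\Gamma\|_{L^2}\lesssim q\sqrt{\log N},\qquad N\|H_\Gamma\|_{\rm op}\lesssim\frac1q,\qquad\sqrt N\sup_y\|H_\Gamma(y,\cdot)\|_{L^2}\preccurlyeq N^{-1/2}.
\end{equation}
Furthermore $\|H_{\Gamma_1}\|_\infty\preccurlyeq(Nr_1)^{-1}=N^{-1/16}$. Proposition \ref{GLZ} with $u=7R$ bounds the double sum by $CR/q$. The single sum is $O(1)$ by (G1). This proves (G3).

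For (G4) we use the kernel $\int_t^{t+\delta}H_{\Gamma_2}(t',\bar y(t'),\bar y'(t'))\,\dd t'$. The characteristics transport $f^\zeta$. So this kernel is centered, and it satisfies \eqref{norms} with an extra factor $\delta$. By \eqref{score} and \eqref{pass}, its supremum is $\preccurlyeq1/N$, and $R^2/N$ is much smaller than $\delta$. Proposition \ref{GLZ} bounds the double sum by $C\delta R/q$. The single sum is negligible: $\Gamma_2$ and $\Gamma_3$ are odd and $\rho^\zeta$ is Lipschitz, so
\begin{equation}\label{odd}
|\Gamma_2*\rho^\zeta|+|\Gamma_3*\rho^\zeta|\lesssim r_1^2 .
\end{equation}

\smallskip
\textbf{3. Close pairs.} Let $r\in\{r_1,r_2\}$. An $r$-close pair stays within distance $4r$ for a time at least $cr/R$. As $\rho^\zeta$ is bounded, a given pair is $r$-close with probability $p_r\preccurlyeq r\delta$. The probability that there are $n$ disjoint $r$-close pairs is at most $(N^2p_r)^n/n!$. This is below $e^{-7R}$ once $n\ge C(N^2p_r+R)$. By (G1), each particle belongs to $O(R)$ such pairs. So their total number is $\preccurlyeq1+N^2r\delta$, which is (G5).
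\end{proof}

The next lemma is deterministic. It compares the true motion with the characteristics over one window.

\begin{lem}\label{window}
Let $t\le T-\delta$ and $t\le t^*\le t+\delta$. Suppose that $Y(t)\in\mathcal G(\zeta,t)$, and that all interparticle distances are at least $e^{-5R}$ on $[t,t^*]$. Then on $[t,t^*]$,
\begin{equation}\label{dev}
|\xi_i-\bar\xi_i|\preccurlyeq N^{-1/2},\qquad|x_i-\bar x_i|\preccurlyeq N^{-5/4}.
\end{equation}
The integral $\int_t^{t^*}\mathcal D[\Gamma_2+\Gamma_3](t',Y(t'))\,\dd t'$ is $O(1)$. If $t^*=t+\delta$, it is $O(\delta R/q)$.
\end{lem}

\begin{proof} There are two steps.

\smallskip
\textbf{1. Clusters.} Link two particles if $|x_{ij}(t)|\le8R\delta$, and call the connected components clusters. A cluster with $R^2$ or more particles would put $R^2$ of them in a disc of radius $8R^3\delta<N^{-1/2}$, contrary to (G1). So clusters have fewer than $R^2$ particles, and we may lift each of them to $\R^2$.

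While all speeds are at most $2R$, particles in different clusters keep at least half their initial distance. Summing (G1) over dyadic annuli shows that the force from other clusters is $\preccurlyeq1$. The same bound holds for the Lorentz force, and for the contribution of the smooth kernel $-\nabla V-x/(2\pi|x|^2)$ within the cluster.

Proposition \ref{cluster} therefore applies to each cluster, with $g=(2\pi N\eps)^{-1}$ and $L=5R$, because the time integral of these forces is $\preccurlyeq\delta$, hence below $\sqrt g$. It shows that velocities change by $\preccurlyeq N^{-1/2}$. In particular no speed reaches $2R$. For $i,j$ in the same cluster it also gives
\begin{equation}\label{truepass}
\int_t^{t^*}\frac{|w_{ij}|}{|x_{ij}|}\,\dd t'\preccurlyeq1 .
\end{equation}
Since $\bar\xi_i$ changes by $\preccurlyeq\delta$, we obtain \eqref{dev}.

\smallskip
\textbf{2. Entropy production.} By \eqref{odd}, the single sums in \eqref{D} are $\preccurlyeq N^{-7/8}$, and we discard them. The position error in \eqref{dev} is much smaller than $r_2$. So only $r_1$-close pairs contribute to $\Gamma_2$, and only $r_2$-close pairs to $\Gamma_3$. Each such pair lies in one cluster.

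By \eqref{score} and \eqref{truepass}, each pair contributes $\preccurlyeq1/N$ to the integral. By (G5), the whole integral is $\preccurlyeq N^{-11/16}$. The part due to $\Gamma_3$ is $\preccurlyeq N^{-7/8}\simeq\delta N^{-1/8}$.

Let now $t^*=t+\delta$. By \eqref{VS}, \eqref{score} and \eqref{dev},
\[
|h_{\Gamma_2}(y_i,y_j)-h_{\Gamma_2}(\bar y_i,\bar y_j)|\preccurlyeq\frac{N^{-5/4}}{r_2}\,\frac{|\bar w_{ij}|+|\bar x_{ij}|}{\max(|\bar x_{ij}|,r_2)}+\frac{N^{-1/2}}{r_2}.
\]
By \eqref{pass}, the time integral of the right side is $\preccurlyeq N^{-1/8}$. Replacing $Y$ by $\bar Y$ in $\int\mathcal D[\Gamma_2]$ therefore costs
\[
\preccurlyeq N^{5/16}N^{-1}N^{-1/8}\simeq\delta N^{-1/16}.
\]
We conclude with (G4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] We divide the argument into four steps.

\smallskip
\textbf{1. A good event for all potentials.} Let $\ell(t)$ be the minimal distance between particles. Let $\mathcal T$ be the set of multiples of $\delta$ or $\delta_0$ in $[0,T]$. Let $\Omega$ be the event that $\ell(0)\ge3e^{-5R}$ and that, for every $\zeta\in\mathcal Z$:
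\begin{itemize}
\item[(a)] if $t\in\mathcal T$ and $\mathcal H_\zeta(t)\le R$, then $Y(t)\in\mathcal G(\zeta,t)$;
\item[(b)] the set of times with $\mathcal H_\zeta(t)\le R$ and $Y(t)\notin\mathcal G(\zeta,t)$ has measure at most $e^{-R}$;
\item[(c)] the set of times with $\mathcal H_\zeta(t)\le R$ and $\ell(t)\le2e^{-5R}$ has measure less than $e^{-5R}/(2N)$.
\end{itemize}
Under $f^\zeta(t)^{\otimes N}$, the event $\ell\le3e^{-5R}$ has probability $O(N^2e^{-10R})$. We combine this and Lemma \ref{typical} with \eqref{liou} and $|\mathcal Z|\le e^R$, using Fubini's theorem and Markov's inequality for (b) and (c). The result is
\[
\mathbb P(\Omega^c)\lesssim N^3e^{-2R},\qquad\text{so that}\qquad\mathbb P(\Omega^c)\le e^{-N^\kappa}.
\]
From now on we fix a trajectory in $\Omega$. The Lorentz force does no work, so energy is conserved. By (G1) at time $0$ and the bound on $\ell(0)$, all speeds stay below $N$.

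\smallskip
\textbf{2. Choice of the potential.} We define $\zeta\in\mathcal Z$ by induction on $n$. The density $f^\zeta(n\delta_0)$, and hence $\zeta_N(n\delta_0)$, depends only on $\zeta$ at earlier times. On $[n\delta_0,(n+1)\delta_0)$, let $\zeta$ be obtained by rounding the Fourier coefficients of $\zeta_N(n\delta_0)$ to the lattice $N^{-2}(\mathbb Z+i\mathbb Z)$, keeping $\zeta$ real. If a rounded coefficient exceeds $N^{-1/3}$, take $\zeta=0$ on that interval instead. This $\zeta$ depends on the trajectory, which is allowed because (a)--(c) hold for all elements of $\mathcal Z$.

Let $T_*\le T$ be the largest time such that $\mathcal H_\zeta\le R$ and $\ell\ge e^{-5R}$ on $[0,T_*]$. If $\ell(T_*)=e^{-5R}$, then $\ell\le2e^{-5R}$ during the preceding time $e^{-5R}/(2N)$. This contradicts (c). Hence $\ell(T_*)>e^{-5R}$.

\smallskip
\textbf{3. The entropy stays small.} We integrate \eqref{dH} over $[0,T_*]$. The first term of \eqref{dH}, the term $\mathcal D[\Gamma_1]$, and $\partial_t\hat\zeta_N$ are always bounded by a power of $N$. So the exceptional times in (b) contribute only $O(e^{-R/2})$ to their integrals.

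For $n\delta_0\le T_*$, (a) and (G2) give $|\hat\zeta_N(n\delta_0,k)|\lesssim q\sqrt{R/N}$. The rounded coefficients are thus never discarded. Both $\rho_N$ and $\rho^\zeta$ satisfy a continuity equation. By (G2) with $b=\xi$, at non-exceptional times,
\[
|\partial_t\hat\zeta_N(t,k)|\lesssim q|k|^{-1}\sqrt{R/N}.
\]
Consequently $|\hat\zeta-\hat\zeta_N|(t,k)\lesssim\delta_0q|k|^{-1}\sqrt{R/N}$ for all $t\le T_*$. By (G2) with $b=\s$ and \eqref{score}, at non-exceptional times,
\[
\Big|\sum_i\s(y_i)\cdot\nabla(\zeta-\zeta_N)(x_i)\Big|\lesssim K^2\cdot\delta_0q\sqrt{R/N}\cdot\sqrt{NR}=R/q .
\]
The term $\mathcal D[\Gamma_1]$ is bounded by (G3). For $\Gamma_2+\Gamma_3$ we use (a) and Lemma \ref{window} on each window of length $\delta$, the last of which may be incomplete. Altogether,
\[
\mathcal H_\zeta(T_*)\le CR/q<R .
\]
Therefore $T_*=T$.

\smallskip
\textbf{4. Conclusion.} At every multiple $t$ of $\delta$, (a) and (G1) give $W_1(\mu_N(t),f^\zeta(t))\le N^{-1/5}$. Within a window, each $y_i$ moves by $\preccurlyeq N^{-1/2}$, and $f$ moves by $O(\delta)$ in $W_1$. With \eqref{Wf} we obtain
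\[
\sup_{t\le T}W_1(\mu_N(t),f(t))\le C(\eps+N^{-1/5})\le C\eps\qquad\text{on }\Omega.\qedhere
\]
\end{proof}

The proof also shows that $\frac1N\sum_i|\xi_i|^2$ stays bounded on $\Omega$. So the empirical density and current converge weakly, in probability, to $1$ and to $\int\xi f\,\dd\xi$.

\section{Close Encounters in \eqref{NB}}\label{sec6}

It remains to prove the estimate used in Lemma \ref{window}. It needs no lower bound on relative velocities, and the minimal distance enters only through its logarithm.

\begin{prop}\label{cluster}
Let $g>0$ and $L\ge1$. Suppose that $x_1,\dots,x_n:[0,t^*]\to\R^2$ satisfy
\[
\dot x_i=\xi_i,\quad\dot\xi_i=g\sum_{j\ne i}\frac{x_{ij}}{|x_{ij}|^2}+b_i(t),\quad\int_0^{t^*}|b_i|\,\dd t\le\sqrt g,\quad e^{-L}\le|x_{ij}|\le1\quad(i\ne j).
\]
Then, with a numerical constant $C$,
\[
\max_{i,t}|\xi_i(t)-\xi_i(0)|\le Cn^6L^{3/2}\sqrt g,\qquad\Theta:=\sum_{i\ne j}\int_0^{t^*}\frac{|w_{ij}|}{|x_{ij}|}\,\dd t\le Cn^{10}L^3 .
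\]
\end{prop}

\begin{proof}
Let $\nu$ be the larger of $\sqrt g$ and $\max_{i,t}|\xi_i(t)-\xi_i(0)|$. In three steps we bound $\nu$ by $\Theta$ and $\Theta$ by $\nu$.

\smallskip
\textbf{1. Velocities.} Let $\eta>0$. Mollifying an indicator function, we find $\Psi\ge0$ that vanishes at the points $\xi_j(0)$, equals $\eta^2$ at distance $\eta$ or more from all of them, and satisfies $|\nabla\Psi|\lesssim\eta$ and $|\nabla^2\Psi|\lesssim1$. By antisymmetry of the forces,
\[
\frac{\dd}{\dd t}\sum_i\Psi(\xi_i)=\frac g2\sum_{i\ne j}\frac{x_{ij}}{|x_{ij}|^2}\cdot\big(\nabla\Psi(\xi_i)-\nabla\Psi(\xi_j)\big)+\sum_i\nabla\Psi(\xi_i)\cdot b_i .
\]
Hence $\sum_i\Psi(\xi_i(t))\lesssim g\Theta+n\eta\sqrt g$. For $\eta=C\sqrt g(\sqrt\Theta+n)$ with $C$ large, this is less than $\eta^2$. Each velocity then stays in one connected component of a union of $n$ discs of radius $\eta$. Thus
\begin{equation}\label{nu}
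\nu\lesssim n\sqrt g\,(\sqrt\Theta+n).
\end{equation}

\smallskip
\textbf{2. Fast pairs.} Link $i$ and $j$ if $|w_{ij}(0)|\le4\nu$, and call the connected components groups. If $i$ and $j$ lie in different groups, then $|w_{ij}(t)-w_{ij}(0)|\le\frac12|w_{ij}(0)|$. The component of $x_{ij}$ along $w_{ij}(0)$ increases at speed at least $\frac12|w_{ij}(0)|$, so $\int|x_{ij}|^{-1}\dd t\lesssim L/|w_{ij}(0)|$. Therefore
\begin{equation}\label{fast}
\int_0^{t^*}\frac{|w_{ij}|}{|x_{ij}|}\,\dd t\lesssim L,\qquad\int_0^{t^*}\frac g{|x_{ij}|}\,\dd t\lesssim\frac{gL}\nu\le L\nu .
\end{equation}

\smallskip
\textbf{3. Slow pairs.} Fix a group of $n'$ particles; all indices in the sums below run over it. Within the group, $|w_{ij}|\le6n\nu$. The function $a(x)=|x|^{1+1/L}$ is convex and $C^1$. For $e^{-L}\le|x|\le1$ it satisfies
\[
|\nabla a|\le2,\qquad x\cdot\nabla a\ge e^{-1}|x|,\qquad\nabla^2a\ge\frac{1}{eL|x|}\,\mathrm{Id}.
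\]
Let $\mathcal M=\sum_{i\ne j}\nabla a(x_{ij})\cdot w_{ij}$ and $A_i=\sum_j\nabla a(x_{ij})$. Then $|\mathcal M|\lesssim n'n^2\nu$, $|A_i|\le2n$, and
\[
\dot{\mathcal M}=\sum_{i\ne j}\nabla^2a(x_{ij})w_{ij}\cdot w_{ij}+2\sum_iA_i\cdot\dot\xi_i .
\]
The forces internal to the group contribute
\[
g\sum_{i\ne l}\sum_j\frac{x_{il}}{|x_{il}|^2}\cdot\big(\nabla a(x_{ij})-\nabla a(x_{lj})\big)\ge\frac ge\sum_{i\ne l}\frac1{|x_{il}|}.
\]
Here every term is nonnegative by convexity, and we kept those with $j=l$. By \eqref{fast}, the other groups and the $b_i$ contribute $O(n'n^2L\nu)$ to the time integral of $\dot{\mathcal M}$. Hence
\[
\sum_{i\ne j}\int_0^{t^*}\frac{|w_{ij}|^2/L+g}{|x_{ij}|}\,\dd t\lesssim n'n^2L\nu .
\]
We use $2|w|\le\sqrt{L/g}\,(|w|^2/L+g)$, sum over the groups, and add \eqref{fast}. This gives $\Theta\lesssim n^3L^{3/2}\nu/\sqrt g$. With \eqref{nu},
\[
\Theta\lesssim n^4L^{3/2}(\sqrt\Theta+n).
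\]
Since $\Theta$ is finite, both claims follow.
\end{proof}

\appendix
\section{A Symbol Estimate}

\begin{lem}\label{symb}
Let $G(\sigma,\eta)$ and all its $\sigma$-derivatives be Schwartz in $\eta\in\R^2$, uniformly for $\sigma\ge0$. For an integer $l\ge0$ and $z=\gamma+i\tau$, let
\[
a(z,k)=\int_0^\infty e^{-z\sigma}\sigma^l\hat G(\sigma,\sigma k)\,\dd\sigma .
\]
Then $|\partial^\beta_{\tau,k}a|\le C_\beta(|z|+|k|)^{-l-1-|\beta|}$ for $\gamma\ge1$. If $G$ does not depend on $\sigma$, this holds for all $\gamma>0$.
\end{lem}

\begin{proof}
A derivative in $\tau$ or $k$ gives an integral of the same type with $l+1$ in place of $l$. So we may take $\beta=0$. If $|k|\ge|z|$, the decay of $\hat G$ gives $|a|\lesssim|k|^{-l-1}$. If $|z|\ge|k|$, we integrate by parts $l+1$ times:
\[
z^{l+1}a=l!\,\hat G(0,0)+\int_0^\infty e^{-z\sigma}\frac{\dd^{l+1}}{\dd\sigma^{l+1}}\big(\sigma^l\hat G(\sigma,\sigma k)\big)\,\dd\sigma .
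\]
The terms in which no derivative falls on the first argument of $\hat G$ are $O(|k|\langle\sigma k\rangle^{-2})$, and their integral is bounded. The other terms are $O(\langle\sigma\rangle^l)$, which is integrable against $e^{-\gamma\sigma}$ for $\gamma\ge1$. They are absent if $G$ does not depend on $\sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} A. Baradat, Nonlinear instability in Vlasov type equations around rough velocity profiles, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, {\bf 37} (2020), 489--547.

\bibitem{BCY} I. Ben-Porat, G.-Q. Chen, and D. Yuan, Supercritical mean--field limit for magnetized Hamiltonian dynamics, Preprint arXiv:2609.00598, 2026.

\bibitem{Br89} Y. Brenier, Une formulation de type Vlasov--Poisson pour les \'equations d'Euler des fluides parfaits incompressibles, Rapport de recherche INRIA 1070, 1989.

\bibitem{Br00} Y. Brenier, Convergence of the Vlasov--Poisson system to the incompressible Euler equations, {\it Comm. Partial Differential Equations}, {\bf 25} (2000), 737--754.

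\bibitem{CR} E. Caglioti and F. Rousset, Quasi-stationary states for particle systems in the mean-field limit, {\it J. Stat. Phys.}, {\bf 129} (2007), 241--263.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, {\it Comm. Pure Appl. Math.}, {\bf 57} (2004), 987--1014.

\bibitem{DJ} M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations, Preprint arXiv:2608.04104, 2026.

\bibitem{FP} M. Feistl-Held and P. Pickl, On the mean-field limit for the Vlasov--Poisson system in two dimensions, Preprint arXiv:2509.17821, 2025.

\bibitem{FG} N. Fournier and A. Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, {\it Probab. Theory Related Fields}, {\bf 162} (2015), 707--738.

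\bibitem{GLZ} E. Gin\'e, R. Lata\l a, and J. Zinn, Exponential and moment inequalities for $U$-statistics, in: {\it High Dimensional Probability II}, Birkh\"auser, 2000, 13--38.

\bibitem{Gr} E. Grenier, Oscillations in quasineutral plasmas, {\it Comm. Partial Differential Equations}, {\bf 21} (1996), 363--394.

\bibitem{GPI} M. Griffin-Pickering and M. Iacobelli, A mean field approach to the quasi-neutral limit for the Vlasov--Poisson equation, {\it SIAM J. Math. Anal.}, {\bf 50} (2018), 5502--5536.

\bibitem{HKH} D. Han-Kwan and M. Hauray, Stability issues in the quasineutral limit of the one-dimensional Vlasov--Poisson equation, {\it Comm. Math. Phys.}, {\bf 334} (2015), 1101--1152.

\bibitem{HKI} D. Han-Kwan and M. Iacobelli, From Newton's second law to Euler's equations of perfect fluids, {\it Proc. Amer. Math. Soc.}, {\bf 149} (2021), 3045--3061.

\bibitem{HKN} D. Han-Kwan and T. T. Nguyen, Ill-posedness of the hydrostatic Euler and singular Vlasov equations, {\it Arch. Ration. Mech. Anal.}, {\bf 221} (2016), 1317--1344.

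\bibitem{HKR} D. Han-Kwan and F. Rousset, Quasineutral limit for Vlasov--Poisson with Penrose stable data, {\it Ann. Sci. \'Ec. Norm. Sup\'er.}, {\bf 49} (2016), 1445--1495.

\bibitem{Ho} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

\bibitem{HR} C. Houdr\'e and P. Reynaud-Bouret, Exponential inequalities, with constants, for $U$-statistics of order two, in: {\it Stochastic Inequalities and Applications}, Birkh\"auser, 2003, 55--69.

\bibitem{JW} P.-E. Jabin and Z. Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces, {\it J. Funct. Anal.}, {\bf 271} (2016), 3588--3627.

\bibitem{NN} P. T. Nam and T. T. Nguyen, Propagation of chaos with singular potentials: a weighted duality approach, Preprint arXiv:2611.25687, 2026.

\bibitem{Ni} T. Nishida, A note on a theorem of Nirenberg, {\it J. Differential Geom.}, {\bf 12} (1977), 629--633.

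\bibitem{Pen} O. Penrose, Electrostatic instabilities of a uniform non-Maxwellian plasma, {\it Phys. Fluids}, {\bf 3} (1960), 258--265.

\bibitem{Ros} M. Rosenzweig, On the rigorous derivation of the incompressible Euler equation from Newton's second law, {\it Lett. Math. Phys.}, {\bf 113} (2023), 13.

\bibitem{RS} M. Rosenzweig and S. Serfaty, The lake equation as a supercritical mean-field limit, {\it J. \'Ec. polytech. Math.}, {\bf 12} (2025), 1019--1068.

\bibitem{Ser} S. Serfaty, Mean field limit for Coulomb-type flows (appendix with M. Duerinckx), {\it Duke Math. J.}, {\bf 169} (2020), 2887--2935.

\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, {\it Lett. Math. Phys.}, {\bf 22} (1991), 63--80.

\end{thebibliography}
\end{document}
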